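\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\cm}{{\mathcal M}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cl}{{\mathcal L}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\ind}{{\bf 1}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The law of the continuum minimum spanning tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The minimum spanning tree of the complete graph on $N$ vertices, rescaled by
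$N^{-1/3}$, converges for the Gromov-Hausdorff-Prokhorov metric to a random
measured real tree. We compute all the finite-dimensional distributions of
this tree. Their Laplace transforms are limits of explicit polynomials, which
are the coefficients of the formal solution of a triangular system of
differential equations built on the Airy function. We deduce that the distance
$D$ between two typical points satisfies $\P(D\le t)\sim t^3/36$ at zero and
$\log\P(D>t)\sim-\frac{\sqrt2}{3}\,t^{3/2}$ at infinity, and that the diameter
has the same upper tail. We also prove that the mass measure of the tree is
determined by its metric.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to compute the law of a basic random measured
metric space, the scaling limit of the minimum spanning tree of the complete
graph. Scaling limits of this kind are taken for the
Gromov-Hausdorff-Prokhorov metric, see Miermont \cite{Mi} and Abraham, Delmas
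and Hoscheit \cite{ADH}. The trees for which this metric was first used come
with a calculus. Aldous \cite{A93} gave the law of the subtree of the Brownian
tree spanned by $k$ random points. For L\'evy trees, the branching property
leads to many exact formulas, and the mass measure can be read from the
metric, see Duquesne and Le Gall \cite{DLG}. But since the
Gromov-Hausdorff-Prokhorov metric is complete, it also produces limits about
which much less can be said.

The minimum spanning tree is the main example. Its local structure was studied
by Aldous \cite{A90}. Addario-Berry, Broutin and Reed \cite{ABR} showed that,
on $N$ vertices, its diameter is of order $N^{1/3}$. Addario-Berry, Broutin,
Goldschmidt and Miermont \cite{ABGM} then proved that it has a scaling limit
$\cm$, a binary real tree of Minkowski dimension $3$, starting from the
scaling limit of the critical random graph \cite{ABG12}. This tree is expected
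to be the universal limit of minimum spanning trees in high dimension, and
Addario-Berry and Sen \cite{AS} proved that it is the limit for random
$3$-regular graphs. Broutin and Marckert \cite{BM} constructed $\cm$ from the
convex minorants of a Brownian motion with parabolic drift, and showed that
its Hausdorff dimension is $3$. The cubic volume growth of the local limit is
studied in \cite{AB,NT,AnS}. To our knowledge, no formula was available for
the law of a distance in $\cm$, or even for its mean, and it was not known
whether the measure of $\cm$ is a function of its metric.

Theorem \ref{theo:fdd} gives, for every $k$, the joint law of the shape and of
the edge lengths of the subtree of $\cm$ spanned by $k$ random points. These
laws characterize $\cm$. The answer is not a closed form: it is the limit of a
sequence of polynomials defined by a quadratic recursion with explicit
rational coefficients. It is however precise enough to give sharp constants.
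Theorem \ref{theo:D} describes both tails of the distance between two typical
points, and Theorem \ref{theo:diam} gives the upper tail of the diameter. The
exponent $3/2$ which appears there is the one in the upper bound of Nachmias
and Peres \cite{NP} for the diameter of critical percolation clusters.
Finally, Theorem \ref{theo:mass} recovers the measure of $\cm$ from its
metric.

We use the description of $\cm$ by cycle breaking from \cite{ABGM,AS}, and the
description of continuum random graphs by cubic graphs from \cite{ABG10}.
Wright \cite{W} counted connected graphs by deleting one edge. Our main
observation is that the first step of cycle breaking is a deletion of this
kind, and that Wright's equation remains closed when one keeps track of the
distances in the final tree. For the uniform estimates we also borrow two
ideas from \cite{ABR,ABGM}: the approximation of the tree by a geometric
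sequence of subtrees, and the exchangeability of what is grafted on them.

The results are stated in Section \ref{sec:main}, and Section \ref{sec:appli}
translates them for finite graphs. Section \ref{sec:fdd} contains the proofs
concerning finitely many points. The diameter and the measure are treated in
Section \ref{sec:unif}.

\section{Main results}\label{sec:main}

\subsection{The continuum minimum spanning tree}

Let $\K$ be the set of compact metric spaces endowed with a Borel probability
measure, up to measure-preserving isometries. The Gromov-Hausdorff-Prokhorov
distance between $(X,d,\mu)$ and $(X',d',\mu')$ is the infimum of
$d_{\rm H}(X,X')+d_{\rm P}(\mu,\mu')$ over all isometric embeddings of $X$ and
$X'$ in a common space, where $d_{\rm H}$ and $d_{\rm P}$ are the Hausdorff
and Prokhorov metrics. It makes $\K$ a Polish space, see \cite{Mi,ADH}.

Give independent uniform weights to the edges of the complete graph on $N$
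vertices. Let $\cm_N$ be the spanning tree of minimal total weight, with its
graph distance and the uniform probability measure on its vertices. By
\cite{ABGM}, when distances are multiplied by $N^{-1/3}$, the tree $\cm_N$
converges in law in $\K$ to a random real tree $\cm=(M,d,\mu)$. Almost surely
$M$ is binary, and $\mu$ has no atom and is carried by the leaves.

Let $(\xi_i,i\ge1)$ be, conditionally on $\cm$, independent points with law
$\mu$. We set:
\[
D=d(\xi_1,\xi_2).
\]
For $k\ge2$, a $k$-shape is a finite tree with $k$ labelled leaves, whose
other vertices have degree $3$. It has $2k-3$ edges. The subtree of $M$
spanned by $\xi_1,\dots,\xi_k$ is described by a $k$-shape $\tau_k$ and by the
lengths $(L_e)$ of its edges.

\subsection{Finite-dimensional distributions}

We define $b_1=1/2$ and, for $s\ge2$:
\begin{equation}\label{eq:b}
b_s=\frac{3s-4}{2}\,b_{s-1}+\frac12\sum_{a=1}^{s-1}b_ab_{s-a}.
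\end{equation}
Up to normalization these are Wright's constants. It is classical, see
\cite{J} where $K_s=2^{-s-1}b_s$, that:
\begin{equation}\label{eq:basymp}
b_s\sim\frac1\pi\Big(\frac32\Big)^s(s-1)!\qquad\text{as }s\to\infty.
\end{equation}
For $n\ge1$, we set:
\[
g_n=\frac3\pi\Big(\frac32\Big)^{(n-1)/3}\,\Gamma\Big(\frac{n+2}3\Big).
\]

We attach a variable $\theta_e$ to each edge $e$ of a shape $\tau$. Cutting
$e$ in its middle produces two shapes $\tau'_e$ and $\tau''_e$. Each of them
contains one half of $e$, to which we give the variable $\theta_e$.

\begin{defi}\label{defi:F}
For a $k$-shape $\tau$, the polynomials $F^\tau_n$ in the variables
$(\theta_e)$ are defined as follows. We set $F^\tau_n=0$ for $n<2k-3$ and
$F^\tau_{2k-3}=1$. If $\tau$ is a single edge $e$, we also set
$F^\tau_2=\theta_e$. For all other values of $n$:
\begin{equation}\label{eq:rec}
nF^\tau_n=\frac{(n-1)(n-3)}2\,F^\tau_{n-3}
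+\sum_{r\ge1}(n-3r)\,b_r\,F^\tau_{n-3r}
+\sum_{e\in\tau}\ \sum_{p+q=n+1}F^{\tau'_e}_pF^{\tau''_e}_q .
\end{equation}
\end{defi}

The polynomial $F^\tau_n$ appears in the right-hand side with coefficient
$k<n$, and the other terms involve a smaller index or a smaller shape. So
\eqref{eq:rec} is indeed a recursive definition.

\begin{theo}\label{theo:fdd}
For every $k\ge2$, every $k$-shape $\tau$ and all complex numbers
$(\theta_e)$, we have:
\begin{equation}\label{eq:fdd}
\E\Big[\ind_{\{\tau_k=\tau\}}\exp\Big(\sum_{e\in\tau}\theta_eL_e\Big)\Big]
=\lim_{n\to\infty}\ \sum_{i=n}^{n+2}\frac{F^\tau_i}{(4i)^{(k-2)/3}\,g_i}\cdot
\end{equation}
The expectation converges absolutely, and the convergence also holds
coefficient by coefficient.
\end{theo}

The measure $\mu$ has full support (this follows for instance from Lemma
\ref{lem:lower}). Hence, by the reconstruction theorem \cite{GPW}, Formula
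\eqref{eq:fdd} determines the law of $\cm$ in $\K$.

\begin{rem}
Consider the formal series $F_\tau(z)=\sum_nF^\tau_n\,(2z)^{-n/2}$ and
$A(z)=\sqrt{2z}-\sum_{r\ge1}b_r(2z)^{(1-3r)/2}$. Equation \eqref{eq:b} reads
$A'+A^2=2z$, so that $A$ is the expansion at $+\infty$ of the logarithmic
derivative of the Airy function $\mathrm{Bi}(2^{1/3}z)$. Equation
\eqref{eq:rec} reads:
\[
\frac12\,\frac{d^2F_\tau}{dz^2}+A\,\frac{dF_\tau}{dz}
+\sum_{e\in\tau}F_{\tau'_e}F_{\tau''_e}=0 .
\]
For a single edge this is $\frac12F''+AF'+F^2=0$. For $k\ge3$ the equation is
linear in $F_\tau$. The series $F_\tau$ diverge, and Theorem \ref{theo:fdd}
says that the law of $\cm$ is encoded in the rate at which they do.
\end{rem}

When $\tau$ is a single edge, we write $F_n(\theta)$ for $F^\tau_n$. Then
$F_1=1$, $F_2=\theta$ and, for $n\ge3$:
\begin{equation}\label{eq:rec2}
(n-2)F_n=\frac{n(n-3)}2\,F_{n-3}
+\sum_{\substack{p+q=n+1\\ p,q\ge2}}F_pF_q
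+\sum_{r\ge2}(n-3r)\,b_r\,F_{n-3r}.
\end{equation}
Thus $F_3=\theta^2$, $F_4=\theta^3+1$ and $F_5=\theta^4+\frac73\theta$.
Extracting the coefficient of $\theta$, we get for instance
$\E[D]=\lim_s u_s/g_{3s+2}$, where $u_0=1$ and:
\[
u_s=\frac{9s^2-1}{6s}\,u_{s-1}
+\sum_{a=0}^{s-1}\Big(2-\frac as\Big)b_{s-a}\,u_a .
\]

\subsection{Typical distance and diameter}

\begin{theo}\label{theo:D}
$ $
\begin{itemize}
\item[(i)] As $\theta\to+\infty$ and $t\to+\infty$, we have:
\[
\log\E\big[\e^{\theta D}\big]\sim\frac23\,\theta^3
\quad\text{and}\quad
\log\P(D>t)\sim-\frac{\sqrt2}3\,t^{3/2}.
\]
\item[(ii)] As $\theta\to+\infty$ and $t\to0$, we have:
\[
\E\big[\e^{-\theta D}\big]=\frac1{6\theta^3}+O(\theta^{-4})
\quad\text{and}\quad
\P(D\le t)\sim\frac{t^3}{36}\cdot
\]
\end{itemize}
\end{theo}

For comparison, $\P(D>t)=\e^{-t^2/2}$ in the Brownian tree.

\begin{theo}\label{theo:diam}
As $t\to+\infty$, we have $\log\P(\diam(M)>t)\sim-\frac{\sqrt2}3\,t^{3/2}$.
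\end{theo}

\subsection{The measure is a function of the metric}

A subset of a compact metric space is $\eps$-separated if its points are at
mutual distances larger than $\eps$. An $\eps$-packing is an $\eps$-separated
subset with the largest possible cardinal. For $\cx=(X,d,\mu)\in\K$, we set:
\[
\Delta_\eps(\cx)=\sup\Big\{d_{\rm P}\Big(\frac1{\#A}\sum_{x\in A}\delta_x,\,
\mu\Big);\ A\text{ is an $\eps$-packing of }X\Big\}.
\]

\begin{theo}\label{theo:mass}
As $\eps\to0$, $\Delta_\eps(\cm)$ converges to $0$ in probability. In
particular, $\mu$ is almost surely determined by the metric space $(M,d)$.
\end{theo}

\section{Application to finite graphs}\label{sec:appli}

Let $B_N(r)$ be the number of vertices of $\cm_N$ at graph distance at most
$r$ from a given vertex. The convergence of $\cm_N$, the portmanteau theorem
and Theorems \ref{theo:D} and \ref{theo:diam} give the following.

\begin{cor}
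We have:
\begin{align*}
\lim_{t\to0}\ \limsup_{N\to\infty}\
\Big|\frac{\E[B_N(tN^{1/3})]}{t^3N}-\frac1{36}\Big|&=0,\\
\lim_{t\to\infty}\ \limsup_{N\to\infty}\
\Big|\frac{\log\P(\diam(\cm_N)>tN^{1/3})}{t^{3/2}}+\frac{\sqrt2}3\Big|&=0 .
\end{align*}
\end{cor}

By \cite{AS}, the minimum spanning tree of a uniform $3$-regular graph on $N$
vertices converges to $\cm$ when distances are divided by $(6N)^{1/3}$. So the
same statements hold for this tree, with $t(6N)^{1/3}$ in place of $tN^{1/3}$.

\section{Subtrees spanned by finitely many points}\label{sec:fdd}

From now on, $C$ and $c$ denote positive constants whose values may change.

\subsection{First results}

Let $s,k\ge0$ be such that $E(s,k)=3s+2k-3$ is positive. We consider the
connected multigraphs with $k$ labelled leaves, whose other vertices have
degree $3$, and whose surplus (number of edges, minus number of vertices, plus
one) is $s$. They have $E(s,k)$ edges. We give each of them the weight
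$1/\#\mathrm{Aut}$, where automorphisms act on half-edges and fix the leaves,
and we let $c_{s,k}$ be the sum of these weights. Choosing the edge lengths
according to Lebesgue measure, we obtain a measure $\nu_{s,k}$ on metric
graphs. We set $\nu_{s,k}=0$ for the other values of $(s,k)$.

We write $|G|$ for the total length of a metric graph $G$, and $dy$ for its
length measure. A leg is an edge which ends at a leaf. The core of $G$ is its
largest subgraph without leaves. We denote by $G_{s,k}$ a random graph with
law $c_{s,k}^{-1}\e^{-|G|}\nu_{s,k}(dG)$. Its edge lengths are independent
standard exponential variables.

\begin{lem}\label{lem:cut}
Let $(G,y)$ be distributed according to $\nu_{s,k}(dG)\,dy$.
\begin{itemize}
\item[(i)] If we attach at $y$ a new leg, with length distributed according to
Lebesgue measure, we get the measure $\nu_{s,k+1}$.
\item[(ii)] If we cut $G$ at $y$ and order the two new leaves at random, we
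get the measure:
\[
\frac12\,\nu_{s-1,k+2}+\frac12\sum_{a=0}^s\ \sum_{I\subset\{1,\dots,k\}}
\nu_{a,\#I+1}\otimes\nu_{s-a,k-\#I+1},
\]
where $I$ is the set of old leaves in the first component.
\end{itemize}
\end{lem}

\begin{proof}
A graph with a marked oriented edge is the same thing as a graph with one
marked vertex of degree $2$ whose two half-edges are ordered. This
identification respects the weights $1/\#\mathrm{Aut}$, by the
orbit-stabilizer formula. The map sending the length of an edge and a position
on it to the lengths of its two parts preserves Lebesgue measure. Hence
$\nu_{s,k}(dG)\,dy$ is the analogue of $\nu_{s,k}$ for graphs with one marked
vertex of degree $2$. Attaching a leg at this vertex is a bijection onto the
graphs with $k+1$ leaves, which gives (i). Splitting it gives (ii), where the
factor $1/2$ comes from the ordering.
\end{proof}

We write $\langle\varphi\rangle_{s,k}=\int\varphi(G)\e^{-|G|}\nu_{s,k}(dG)$.
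Assume that $\varphi$ is homogeneous of degree $j$ in the edge lengths, and
extend it to graphs with one more leaf by deleting the last leg. By (i) and
scaling, we have:
\begin{equation}\label{eq:leg}
\langle\varphi\rangle_{s,k+1}=\big\langle|G|\varphi\big\rangle_{s,k}
=(E(s,k)+j)\,\langle\varphi\rangle_{s,k}.
\end{equation}
In particular $c_{s,k+1}=E(s,k)c_{s,k}$. For $k=1$ and $s\ge2$, point (ii)
then gives:
\[
(3s-1)c_{s,1}=\frac{(3s-4)(3s-2)}2\,c_{s-1,1}+c_{s,1}
+\sum_{a=1}^{s-1}(3a-1)c_{a,1}c_{s-a,1}.
\]
After symmetrizing the sum, this is \eqref{eq:b}. Since $c_{1,1}=1/2$, we get
$c_{s,1}=b_s$. We write $c_s=c_{s,2}$. Then $c_0=1$, and $c_s=(3s-1)b_s$ for
$s\ge1$, so that $c_s\sim g_{3s+1}$ by \eqref{eq:basymp}.

We now recall the cycle breaking of a connected metric graph $G$, from
\cite{ABGM}. Let $y_1,y_2,\dots$ be independent uniform points of $G$. At step
$i$, cut the current graph at $y_i$ if $y_i$ lies on one of its cycles, and do
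nothing otherwise. After finitely many cuts we get a tree, which we denote by
$\widehat G$. Cutting at a point which lies on no cycle does not change the
cycles. So we may equally well cut at every $y_i$, and glue back at the end
the cuts which disconnected a component. In particular, conditionally on
$y_1$, the tree $\widehat G$ is obtained as follows: cut $G$ at $y_1$, break
independently the cycles of the resulting components, and glue them back if
there are two. We call this the first-cut decomposition. Notice also that
deleting a leg commutes in law with cycle breaking.

Let $\ch_s$, for $s\ge2$, be the continuum random graph with unit mass and
surplus $s$. It is the limit of the uniform connected graph with $N$ vertices
and surplus $s$, rescaled by $N^{-1/2}$. We shall use three known facts.
\begin{itemize}
\item[(a)] Break the cycles of $\ch_s$, by cutting its core as above, and
multiply distances by $(12s)^{1/6}$. The resulting measured tree converges in
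law to $\cm$ in $\K$ as $s\to\infty$. This is the form given in \cite{AS} to
the construction of \cite{ABGM}.
\item[(b)] For $k\ge0$, the subgraph of $\ch_s$ spanned by its core and by $k$
independent points sampled from its mass measure has a law proportional to
$|G|\,\e^{-|G|^2/2}\nu_{s,k}(dG)$. See the stick-breaking construction in
\cite{ABG10}, and \cite{GHS}.
\item[(c)] The space $\ch_s$ is obtained by replacing the $3s-3$ edges of a
cubic graph by independent Brownian trees, rescaled so that their masses have
the Dirichlet$(\frac12,\dots,\frac12)$ law, see \cite{ABG10}.
\end{itemize}

We set $\sigma_s=(2/(3s))^{1/3}$. Let $\ct_s$ be the tree obtained by breaking
the cycles of the core of $G_{s,1}$, with distances multiplied by $\sigma_s$,
and endowed with its normalized length measure.

\begin{lem}\label{lem:cv}
As $s\to\infty$, the tree $\ct_s$ converges in law to $\cm$ in $\K$. For
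$k\ge2$, the shape and the edge lengths, multiplied by $\sigma_s$, of the
subtree of $\widehat G_{s,k}$ spanned by the $k$ labelled leaves converge in
law to $(\tau_k,(L_e))$.
\end{lem}

\begin{proof}
Once rescaled to unit length, the cores of $\ch_s$ and of $G_{s,1}$ have the
same law. Their lengths are equivalent in probability to $\sqrt{3s}$ and $3s$,
and $(12s)^{1/6}\sqrt{3s}=3s\sigma_s$. So it is enough to compare the tree in
(a) with its subtree $T$ coming from the core, endowed with its normalized
length measure $\lambda$.

By (c), every point of $\ch_s$ is within $s^{-1/3}$ of the core with
probability tending to $1$. So the Hausdorff distance between the two rescaled
trees goes to $0$. Let $\bar\mu$ be the projection of the mass measure on $T$.
By (b) and Lemma \ref{lem:cut}, given $T$, the projections of two sampled
points are either independent with law $\lambda$, or equal with law $\lambda$.
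The second case has total probability $1/(3s-1)$. Thus
$\E[(\bar\mu(B)-\lambda(B))^2]\le1/(3s-1)$ for every Borel set $B$ chosen as a
function of $T$. By (a), for each $\eta>0$ we can partition $T$ into a tight
number of sets of diameter at most $\eta$. Hence $d_{\rm P}(\bar\mu,\lambda)$
goes to $0$ in probability, which proves the first claim.

With probability tending to $1$, the $k$ legs of $G_{s,k}$ are attached
directly to the core. They are then attached at independent uniform points,
and their lengths are tight. So the rescaled distances between the $k$ leaves
converge in law to $(d(\xi_i,\xi_j))$. The shape and the edge lengths are
continuous functions of these distances at any binary tree with positive edge
lengths. This gives the second claim.
\end{proof}

\subsection{The recursion}

Let $\tau$ be a $k$-shape and let $G$ be a graph with $k$ leaves. We denote by
$\varphi^\tau_j(G)$ the expectation of $(\sum_e\theta_e\ell_e)^j/j!$ on the
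event that the labelled leaves span in $\widehat G$ a subtree of shape $\tau$,
where $(\ell_e)$ are the edge lengths of this subtree. The function
$\varphi^\tau_j$ is homogeneous of degree $j$.

\begin{prop}\label{prop:rec}
We have $F^\tau_n=\sum\langle\varphi^\tau_j\rangle_{s,k}$, where the sum is
over all $s,j\ge0$ such that $E(s,k)+j=n$.
\end{prop}

\begin{proof}
The sum has the right values for $n\le2k-3$, and for $k=n=2$. We check that it
satisfies \eqref{eq:rec}. Let $n=E(s,k)+j$. By \eqref{eq:leg}, we have:
\[
n\,\langle\varphi^\tau_j\rangle_{s,k}
=\int\nu_{s,k}(dG)\,\e^{-|G|}\int_Gdy\ \varphi^\tau_j(G\mid y_1=y),
\]
where the last factor is the conditional expectation given the first cut. We
apply Lemma \ref{lem:cut} (ii) and the first-cut decomposition. There are
three cases.

If the cut does not disconnect $G$, the two new legs play no role. Using
\eqref{eq:leg} twice, we get the contribution
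$\frac12(n-1)(n-3)\langle\varphi^\tau_j\rangle_{s-1,k}$.

If the cut detaches a component with surplus $r\ge1$ and no labelled leaf,
this component and the new leg of the other one play no role. The contribution
is $b_r(n-3r)\langle\varphi^\tau_j\rangle_{s-r,k}$.

Otherwise the cut splits the labelled leaves into two non-empty sets. The
shape is $\tau$ if and only if this split is induced by an edge $e$ of $\tau$,
and the two components, with their new leaves, give the shapes $\tau'_e$ and
$\tau''_e$. The length of $e$ is then the sum of the lengths of its two
halves. By the binomial formula, the contribution is:
\[
\sum_{e\in\tau}\sum_{a=0}^s\sum_{i=0}^j
\langle\varphi^{\tau'_e}_i\rangle_{a,k'}\,
\langle\varphi^{\tau''_e}_{j-i}\rangle_{s-a,k''},
\]
where $k'$ and $k''$ are the numbers of leaves of $\tau'_e$ and $\tau''_e$.
Since $k'+k''=k+2$, we have $E(a,k')+E(s-a,k'')+j=n+1$. Summing over $(s,j)$
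gives \eqref{eq:rec}.
\end{proof}

Let $X_s$ be the distance between the two labelled leaves in
$\widehat G_{s,2}$. We set $f_{s,j}=c_s\E[X_s^j]/j!$. By Proposition
\ref{prop:rec}, this is the coefficient of $\theta^j$ in $F_{3s+1+j}$.

\begin{lem}\label{lem:mono}
For $j\ge1$, the sequence $(f_{s,j}/g_{3s+1+j},\,s\ge0)$ is non-decreasing.
\end{lem}

\begin{proof}
All the polynomials have non-negative coefficients. For $n\ge5$, keep in
\eqref{eq:rec2} only the first term and the term $p=4$. As $F_4(0)=1$ and
$n(n-3)+2=(n-1)(n-2)$, the coefficients of $F_n$ are at least those of
$\frac{n-1}2F_{n-3}$. We conclude since $g_n=\frac{n-1}2g_{n-3}$.
\end{proof}

The next bound says that $F_n(\theta)$ grows essentially like $\theta^n$ up to
$n=2\theta^3$, and like $g_n$ afterwards.

\begin{lem}\label{lem:major}
For every $\delta\in(0,1)$, there exists $C$ such that for $\theta$ large
enough:
\[
\sup_{n\ge1}\frac{F_n(\theta)}{g_n}\le
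C\exp\Big(\frac23(1+\delta)^6\theta^3\Big).
\]
\end{lem}

\begin{proof}
Let $\rho=(1+\delta)^2\theta$ and $N=\lceil2\rho^3\rceil$. For a constant
$\kappa\ge1$ to be chosen, we set:
\[
r_i=\max\Big(\rho^3,\ \frac{i+1}2+\kappa\rho\,i^{-1/3}\Big)^{1/3},\quad
U_n=\prod_{i=1}^{n-1}r_i,\quad
w_n=\big(1+\delta((n\wedge N)-1)\big)^{-2}.
\]
We take $\theta$ large enough, depending on $\kappa$, so that $r_i=\rho$ for
$i\le20$. By convexity, $(r_i)$ is then non-decreasing. For $q\le n$, we have
$w_q/w_n\le(n/q)^2\wedge N^2$.

We prove by induction that $F_n\le U_nw_n$. This is an equality for
$n\in\{1,2\}$. For $n\ge3$, replace each $F_i$ by $U_iw_i$ in the three terms
of the right-hand side of \eqref{eq:rec2}, and divide them by $(n-2)U_nw_n$.
Call the results $S_1$, $S_2$ and $S_3$. We need $S_1+S_2+S_3\le1$. We first
assume that $n\ge20$, and we set $y=1\wedge(\rho n^{-1/3})$. Until $\kappa$ is
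chosen, the constants depend only on $\delta$.

Let $x=\frac{n-1}2+\kappa\rho n^{-1/3}$. We have:
\[
\frac{U_n}{U_{n-3}}\ge\big(x(x^2-\tfrac14)\big)^{1/3}\ge x-\frac1n
\ge\frac{n-1}2+(\kappa-1)y .
\]
Moreover $w_{n-3}/w_n\le1+Cy/n$, because either this ratio equals $1$, or
$n<N+3$ and $y\ge1/2$. Therefore:
\[
S_1\le\frac{1+Cy/n}{1+2(\kappa-1)y/n}\cdot
\]

In $S_2$ we may assume by symmetry that $p\le q$. Then $w_q\le4w_n$ and
$U_pU_q/U_n=\prod_{i=1}^{p-1}r_i/r_{n-i}$. All the factors are at most $1$,
and those with $i\le4$ are at most $2y$. As $\sum_{p\le N}w_p\le C$ and
$nw_Ny^3\le w_N\rho^3\le C$, we get:
\[
S_2\le\frac Cn\Big(y\sum_{p\le N}w_p+nw_Ny^4\Big)\le\frac{Cy}n\cdot
\]

In $S_3$, write $q=n-3r$. By \eqref{eq:basymp} and Stirling's formula, we have
$b_r\le Cr^{-2/3}2^{-r}((3r)!)^{1/3}$. Since $r_i^3\ge(i+1)/2$, we also have
$U_n/U_q\ge2^{-r}(n!/q!)^{1/3}$. So the term of index $r$ is at most:
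\begin{equation}\label{eq:S3}
C\,\frac qn\,\frac{w_q}{w_n}\,r^{-2/3}\binom nq^{-1/3}.
\end{equation}
This is $O(n^{-2})$ for $r\in\{2,3\}$, and $O(n^{-3})$ for $12\le q\le n-12$.
For $q\le11$, we use that $r_{12}=\dots=r_{17}=\rho$. This improves
\eqref{eq:S3} by a factor $C\rho^{-6}$, which compensates $w_q/w_n\le N^2$,
and the term is $O(n^{-2})$. Hence $S_3\le Cn^{-2}\le Cy/n$.

With the same constant $C$ in these three bounds, we choose $\kappa=3C+1$.
Since $1/(1+u)\le1-u/2$ on $[0,1]$, we get $S_1+S_2+S_3\le1$ for
$n\ge20\vee2\kappa$. For each of the finitely many remaining values of $n$,
$S_1+S_3$ goes to $0$ as $\theta\to\infty$, while for large $\theta$ the term
$S_2$ is the average of the $n-2$ numbers:
\[
\Big(\frac{1+\delta(n-1)}{(1+\delta(p-1))(1+\delta(q-1))}\Big)^2<1 .
\]
So the induction is complete for $\theta$ large enough.

Finally, $g_n$ is of the order of $(n!/2^n)^{1/3}$, and:
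\[
r_i^3\le\Big(\rho^3\vee\frac{i+1}2\Big)
\Big(1+\frac{\kappa\rho\,i^{-1/3}}{\rho^3\vee(i/2)}\Big).
\]
The product over $i\ge1$ of the last factors is bounded uniformly in $\rho$.
We deduce that
$(U_n/g_n)^3\le C\prod_{2\le i\le2\rho^3}(2\rho^3/i)\le C\e^{2\rho^3}$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:fdd} and of (i) of Theorem
\ref{theo:D}}

Fix $\tau$ and $(\theta_e)$, and let $\bar\theta=k\max_e|\theta_e|$. For
$s,j\ge0$ and $i=E(s,k)+j$, we set:
\[
a_{s,j}=\frac{\langle\varphi^\tau_j\rangle_{s,k}}{(4i)^{(k-2)/3}\,g_i}\cdot
\]
The total length of the subtree spanned by the labelled leaves is at most the
sum of the distances from the first leaf to the others. By convexity, symmetry
and \eqref{eq:leg}, we get
$|\langle\varphi^\tau_j\rangle_{s,k}|\le\bar\theta^j\,i^{k-2}f_{s,j}$. We also
have $g_i\ge c\,i^{(2k-4)/3}g_{3s+1+j}$. Lemma \ref{lem:major}, applied at a
large $\theta\ge2\bar\theta$, gives:
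\begin{equation}\label{eq:dom}
|a_{s,j}|\le C\,\bar\theta^j\,\frac{f_{s,j}}{g_{3s+1+j}}\le C\,2^{-j},
\end{equation}
uniformly in $s$ and $j$.

For fixed $j$, as $s\to\infty$, we have $c_{s,k}\sim(3s)^{k-2}g_{3s+1}$ and
$g_i\sim(3s/2)^{(2k-4+j)/3}g_{3s+1}$. Hence:
\[
(4i)^{(k-2)/3}g_i\sim c_{s,k}\,\sigma_s^{-j}.
\]
So \eqref{eq:dom}, with all $\theta_e=1$, shows that every moment of the
rescaled edge lengths is bounded in $s$. By Lemma \ref{lem:cv}, we deduce:
\[
\lim_{s\to\infty}a_{s,j}
=\frac1{j!}\,\E\Big[\ind_{\{\tau_k=\tau\}}\Big(\sum_e\theta_eL_e\Big)^j\Big].
\]
For given $n$ and $j$, there is exactly one integer $s=s(n,j)$ such that
$E(s,k)+j$ belongs to $\{n,n+1,n+2\}$, and it goes to infinity with $n$. By
Proposition \ref{prop:rec}, the sum in \eqref{eq:fdd} equals
$\sum_ja_{s(n,j),j}$, where terms with $s(n,j)<0$ are zero. Theorem
\ref{theo:fdd} follows by dominated convergence.

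In particular, by Lemma \ref{lem:mono}, we have for $j\ge1$ and $s\ge0$:
\begin{equation}\label{eq:moment}
\frac{f_{s,j}}{g_{3s+1+j}}\le\frac{\E[D^j]}{j!}\cdot
\end{equation}
As $f_{0,j}=1$, we get for $\theta>0$:
\[
\E\big[\e^{\theta D}\big]\ge\sum_{i\ge1}\frac{\theta^{3i}}{g_{3i+1}}
=\frac\pi3\big(\e^{2\theta^3/3}-1\big).
\]
With Lemma \ref{lem:major}, this proves that
$\log\E[\e^{\theta D}]\sim\frac23\theta^3$. Thus, for every real $u$, the
quantity $t^{-3/2}\log\E[\exp(u\sqrt t\,D)]$ converges to
$\frac23(u\vee0)^3$ as $t\to\infty$. This function is finite and
differentiable, and its Legendre transform is $\frac{\sqrt2}3x^{3/2}$ for
$x\ge0$. The G\"artner-Ellis theorem \cite{DZ}, applied to $D/t$, gives the
asymptotics of $\log\P(D>t)$.

\subsection{Proof of (ii) of Theorem \ref{theo:D}}

For negative $\theta$ there are cancellations in \eqref{eq:rec2}. We shall use
a form of the recursion in which all the terms are positive. For $x>0$, let
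$\psi_s(x)=\E[\exp(-xX_s/|G_{s,2}|)]$. We apply the first-cut decomposition to
this functional, which is homogeneous of degree $0$. After the cut there are
$3s+2$ independent exponential edge lengths. Let $\beta_p$ be the proportion
of the total length carried by $p$ given edges. It has the Beta$(p,3s+2-p)$
law. We get, for $s\ge1$:
\begin{align}
(3s+1)c_s\,\psi_s(x)={}&\frac{3s-2}2\,c_{s-1}
\Big((3s-1)\E[\psi_{s-1}(x\beta_{3s})]+\E[\psi_{s-1}(x\beta_{3s-1})]\Big)
\notag\\
&+\sum_{a=0}^{s-1}(3a+1)c_ab_{s-a}\,\E[\psi_a(x\beta_{3a+2})]
\label{eq:psi}\\
&+\sum_{a=0}^sc_ac_{s-a}\,
\E\big[\psi_a(x\beta_{3a+1})\,\psi_{s-a}(x(1-\beta_{3a+1}))\big].\notag
\end{align}
In the first line, the second term corresponds to the case where one of the
two new legs is attached to the other.

For $s\ge1$ and $\theta>0$, we set:
\[
h_s(\theta)=3s\,\psi_s(3s\theta),\qquad
h(\theta)=\frac{(1+\theta)^2}{3\theta^3}-\frac1{3(1+\theta)},\qquad
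v(\theta)=\frac{(1+\theta)^2}{\theta^4}\cdot
\]

\begin{lem}\label{lem:h}
There exists $C$ such that $|h_s-h|\le Cs^{-1/3}v$ for all $s\ge1$.
\end{lem}

\begin{proof}
Let $e_s=\sup|h_s-h|/v$ and $e^*_s=1+\max_{1\le a<s}e_a$. We have
$0\le h\le v$. For $s\ge1$ the path between the two leaves contains both legs,
so that $\psi_s(x)=O(x^{-2})$. Thus $e_s$ is finite. We assume from now on
that $s$ is large. All the estimates below are uniform in $\theta$. For
$f\in\{h,v\}$ and $u>0$, we have:
\begin{equation}\label{eq:reg}
|\theta f'(\theta)|+|\theta^2f''(\theta)|\le Cv(\theta)
\quad\text{and}\quad v(u\theta)\le(1+u^{-4})v(\theta).
\end{equation}

Divide \eqref{eq:psi} by $(3s+1)c_s$. The coefficients in the right-hand side
now add up to $1$. We call minor the terms $1\le a\le s-2$ of the first sum
and the terms $1\le a\le s-1$ of the second sum. By \eqref{eq:basymp}, their
coefficients are respectively at most:
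\[
\frac as\cdot\frac{C}{(s-a)\binom sa}\qquad\text{and}\qquad
\frac C{s\binom sa}\cdot
\]
In the second sum we may assume by symmetry that $a\ge s/2$, and we bound
$\psi_{s-a}$ by $1$. In both cases we are left with $\psi_a(x\beta_p)$ for
some $p\ge5\vee3a$, and then $\E[(s\beta_p/a)^{-4}]\le C$. So
\eqref{eq:reg} gives:
\[
3s\,\E[\psi_a(3s\theta\beta_p)]
=\frac sa\,\E[h_a(\theta s\beta_p/a)]\le C\,\frac sa\,e^*_s\,v(\theta).
\]
Hence the minor terms contribute $O(s^{-2})e^*_sv$ to $h_s$, and their
coefficients add up to $O(s^{-2})$.

The term $a=0$ of the first sum has coefficient $1/(9s^2-1)$. The density of
$3s\beta_2$ at $t$ differs from $t\e^{-t}$ by at most $Ct/s$. So this term
contributes $\frac1{3s}(1+\theta)^{-2}+O(s^{-2})v$ to $h_s$.

The terms $a=0$ and $a=s$ of the second sum contribute $Qh_s$, and the
remaining terms contribute $Ph_{s-1}$, where:
\begin{align*}
Qf(\theta)&=\frac2{3s+1}\,
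\E\big[f(\theta\beta_{3s+1})\,\e^{-3s\theta(1-\beta_{3s+1})}\big],\\
Pf(\theta)&=\frac s{s-1}\Big(\pi_1\,\E\Big[f\Big(\frac{s\theta\beta_{3s}}{s-1}
\Big)\Big]+\pi_2\,\E\Big[f\Big(\frac{s\theta\beta_{3s-1}}{s-1}\Big)\Big]\Big).
\end{align*}
Here $\pi_1,\pi_2\ge0$ and $\pi_2=O(1/s)$. Since all the coefficients add up
to $1$, we have $\pi_1+\pi_2=1-\frac2{3s}+O(s^{-2})$. We have shown that:
\begin{equation}\label{eq:hs}
h_s=Ph_{s-1}+Qh_s+\frac1{3s(1+\theta)^2}+O(s^{-2})\,e^*_s\,v .
\end{equation}

The mean of $s\beta_{3s}/(s-1)$ is $1+\frac1{3s}+O(s^{-2})$. The law of
$3s(1-\beta_{3s+1})$ is within $O(1/s)$ of the exponential law in total
variation. By Taylor's formula and \eqref{eq:reg}, we get for $f\in\{h,v\}$:
\[
(P+Q)f=f+\frac{\cl f}{3s}+O(s^{-2})\,v,\qquad\text{where}\quad
\cl f=\theta f'+f+\frac{2f}{1+\theta}\cdot
\]
A direct computation gives $\cl h=-(1+\theta)^{-2}$ and $\cl v=-v$. As $P$ and
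$Q$ are positive operators, \eqref{eq:hs} yields:
\[
|h_s-h|\le e_{s-1}Pv+e_sQv+Cs^{-2}e^*_s\,v ,
\]
with $Pv+Qv\le\gamma_sv$, where $\gamma_s=1-\frac1{3s}+Cs^{-2}\le1$, and
$Qv\le v/2$. Take a sequence of values of $\theta$ along which $|h_s-h|/v$
converges to $e_s$, and $Qv/v$ converges to some $q\le1/2$. We get
$(1-q)e_s\le(\gamma_s-q)e_{s-1}+Cs^{-2}e^*_s$, and thus:
\[
e_s\le\gamma_s\,e_{s-1}+Cs^{-2}e^*_s .
\]
This first shows that $(e^*_s)$ is bounded. It then gives:
\[
s^{1/3}e_s\le(1+Cs^{-2})(s-1)^{1/3}e_{s-1}+Cs^{-5/3},
\]
so that $(s^{1/3}e_s)$ is bounded.
\end{proof}

As $|G_{s,2}|/(3s)$ converges to $1$ in probability, Lemma \ref{lem:cv} gives
$\E[\e^{-\theta D}]=\lim_s h_s(\sigma_s\theta)/(3s)$. Recall that
$3s\sigma_s^3=2$. So $h(\sigma_s\theta)/(3s)$ converges to $1/(6\theta^3)$,
and $s^{-4/3}v(\sigma_s\theta)$ converges to a constant times $\theta^{-4}$.
Lemma \ref{lem:h} now gives the first assertion of (ii). The second follows
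from Karamata's Tauberian theorem.

\section{Uniform estimates}\label{sec:unif}

\subsection{First results}

We approximate $\ct_s$ by subtrees whose complexity does not depend on $s$.
Consider the cycle breaking of $G_{s,1}$, in the version where one cuts at
every point $y_i$. We follow one component: each time it is disconnected, we
keep the part with the larger surplus, and we toss a fair coin in case of a
tie. Let $m$ be an integer, which will always be larger than some absolute
constant. We denote by $C_m$ the core of the followed component at the first
time its surplus is at most $m$. If $s>m/2$, the surplus of $C_m$ lies in
$(m/2,m]$.

From that time on, every cycle which meets $C_m$ is contained in $C_m$. So the
later cuts perform the cycle breaking of $C_m$. They turn it into a subtree
$K_m$ of $\widehat G_{s,1}$. The subtrees $K_m$ increase with $m$. For
$m\ge s$, the subtree $K_m$ is $\ct_s$ before rescaling.

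We write $\E_s$ for the expectation in this construction. For a given $s$, we
set $\chi(a)=1$, $\frac12$ or $0$, according to whether $a>s/2$, $a=s/2$ or
$a<s/2$. Then \eqref{eq:b} becomes:
\begin{equation}\label{eq:bchi}
b_s=\frac{3s-4}2\,b_{s-1}+\sum_{a=1}^{s-1}\chi(a)\,b_ab_{s-a}.
\end{equation}
In the next two lemmas, distances are not rescaled.

\begin{lem}\label{lem:propag}
Let $Z\in[0,|C_m|]$ be a function of $C_m$, of the later cuts on $C_m$ and of
some independent randomness, which is homogeneous of degree $1$ in the
lengths. For $s>m/2$ and $j\ge1$, we have:
\[
\frac{\E_s[Z^j]}{(s-2)^{j/3}}\le\max_{m/2<a\le m}\frac{\E_a[Z^j]}{(a-2)^{j/3}}
\cdot
\]
\end{lem}

\begin{proof}
Let $z_s=\E_s[Z^j]$ and $s>m$. We argue as in Proposition \ref{prop:rec}. When
the first cut disconnects the graph, we call $a$ the surplus of the component
which contains the leaf. We get:
\begin{multline*}
(3s-1+j)b_sz_s=\frac{(3s-4+j)(3s-2+j)}2\,b_{s-1}z_{s-1}\\
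+\sum_{a=1}^{s-1}\chi(a)(3a-1+j)b_ab_{s-a}z_a
+\sum_{a=0}^{s-1}\chi(s-a)c_ab_{s-a}z_{s-a}.
\end{multline*}
Move the term $a=0$ to the left, exchange $a$ and $s-a$ in the last sum, and
divide by $3s-2+j$. This gives:
\[
b_sz_s=\frac{3s-4+j}2\,b_{s-1}z_{s-1}+\sum_{a=1}^{s-1}\chi(a)b_ab_{s-a}z_a .
\]
By \eqref{eq:bchi}, we get $z_s\le(1+\frac j{3s-4})\max_{s/2\le a<s}z_a$. We
conclude by induction, since $1+\frac j{3s-4}\le(\frac{s-2}{s-3})^{j/3}$.
\end{proof}

\begin{lem}\label{lem:R}
Let $R$ be the distance in $\widehat G_{s,1}$ from the labelled leaf to $K_m$.
There exists an absolute constant $C$ such that $\E_s[R^j]\le C^jj!$ for all
$s\le2m$ and $j\ge1$.
\end{lem}

\begin{proof}
Let $p_{s,j}=\E_s[R^j]/j!$ and $\alpha_s=10\,(1\vee(s/m))^\kappa$, for a
constant $\kappa$ to be chosen. We prove that $p_{s,j}\le\alpha_s^j$, by
induction on $s$ and then on $j$. For $s\le m$, $R$ is the length of the leg
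and $p_{s,j}=1$. Let $s>m$ and $j\ge1$. If the first cut separates the leaf
from the followed component, then $R$ is the sum of one distance in each
component. Therefore:
\begin{multline*}
(3s-2+j)b_sp_{s,j}=\frac{(3s-4+j)(3s-2+j)}2\,b_{s-1}p_{s-1,j}
+\sum_{a=1}^{s-1}\chi(a)(3a-1+j)b_ab_{s-a}p_{a,j}\\
+\sum_{(a,i)\ne(0,0)}\chi(s-a)f_{a,i}\,b_{s-a}\,p_{s-a,j-i},
\end{multline*}
where $0\le a\le s/2$ and $0\le i\le j$ in the last sum. As
$X_a\le|G_{a,2}|$, we have $\sum_if_{a,i}10^{-i}\le c_a(10/9)^{3a+1}$. By
\eqref{eq:basymp}, we have $c_ab_{s-a}/b_s\le C/\binom sa\le C2^{-a}$. Since
$(10/9)^3<2$, the last sum is at most $C'b_s\alpha_s^j$, with $C'$ an absolute
constant. Using \eqref{eq:bchi}, we get:
\[
p_{s,j}\le\Big(1+\frac1{3s-4}\Big)^j\alpha_{s-1}^j+\frac{C'}s\,\alpha_s^j .
\]
For $\kappa=C'+1$ and $m$ large, we have
$(1+\frac1{3s-4})\alpha_{s-1}\le(1-\frac{C'}s)\alpha_s$. This completes the
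induction.
\end{proof}

From now on, $K_m$ is seen as a subtree of $\ct_s$, so that lengths are
multiplied by $\sigma_s$. Let $H_m$ be the largest distance from a point of
$\ct_s$ to $K_m$.

\begin{prop}\label{prop:H}
There exist absolute constants $C$ and $c$ such that, for all $s>m/2$ and
$u>0$:
\[
\P\big(|K_m|>u\,m^{2/3}\big)\le C\e^{-cu}
\quad\text{and}\quad
\P\big(H_m>u\,m^{-1/3}\big)\le Cm\,\e^{-cu}.
\]
\end{prop}

\begin{proof}
For $a\le m$, the $j$-th moment of the length of the core of $G_{a,1}$ is at
most $(3m)^jj!$. Lemma \ref{lem:propag} gives
$\E[|K_m|^j]\le(Cm^{2/3})^jj!$, and the first bound follows.

Assume $s>m$, and let $R'$ be the distance from a uniform point of $K_{2m}$ to
$K_m$. The leg of $G_{a,1}$ is attached at a uniform point of the core. So
Lemma \ref{lem:R}, and Lemma \ref{lem:propag} with $2m$ in place of $m$, give
$\E[(R')^j]\le(Cm^{-1/3})^jj!$. Let $r=um^{-1/3}$. If some point of $K_{2m}$
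is at distance more than $2r$ from $K_m$, then $K_{2m}$ contains a segment of
length $r$ whose points are all at distance more than $r$ from $K_m$. Hence:
\begin{align*}
\P\big(d_{\rm H}(K_{2m},K_m)>2r\big)
&\le\P\big(|K_{2m}|>um^{2/3}\big)+\frac{um^{2/3}}r\,\P(R'>r)\\
&\le Cm\,\e^{-cu}.
\end{align*}
This bound is trivial if $s\le m$. We may assume that $u$ is large. Apply the
bound to $2^im$ and $(i+1)u$, and sum over $i\ge0$.
\end{proof}

Let $T_1,\dots,T_p$ be the connected components of $\ct_s\setminus K_m$, in a
uniform random order. We see $T_i$ as a tree rooted at the point $x_i$ of
$K_m$ to which it is attached.

\begin{lem}\label{lem:unif}
Conditionally on $K_m$ and on the rooted trees $(T_i)$, the points $(x_i)$ are
independent and uniform on $K_m$.
\end{lem}

\begin{proof}
Let $G$ be the core of $G_{s,1}$. Its density with respect to $\nu_{s,0}$
depends only on $|G|$. We give arrival times to the cuts, so that they form a
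Poisson process with unit rate per unit length.

Consider the pairs $(G,G')$, where $G$ is distributed according to $\nu_{s,0}$
and $G'$ is a connected subgraph of $G$ without leaves, with surplus $a\ge2$,
from which $p$ half-edges leave. Order these half-edges at random. Such a pair
is described by $G'$, by the rest $G''$ of the graph, which has $p$ labelled
leaves, and by the points $x_1,\dots,x_p$ of $G'$ where these leaves are
glued. Iterating the first step of the proof of Lemma \ref{lem:cut}, we see
that the induced measure is of the form
$\nu_{a,0}(dG')\,dx_1\cdots dx_p\,\nu''(dG'')$.

As long as $G'$ receives no cut, the components and their surpluses depend
only on $a$, on $G''$ and on its cuts, since they can be read in the graph
where $G'$ is contracted to a point. So $\{C_m=G'\}$ is the intersection of an
event which depends only on these data and on the coins, and of the event that
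$G'$ receives no cut before a time determined by the same data. On this event,
$K_m$ is determined by $G'$ and its cuts. Moreover $G'$ remains connected
during cycle breaking. So a point of $G''$ lies on a cycle if and only if it
does so in the contracted graph, and the trees $T_i$ are determined by $G''$
and its cuts. None of this involves $(x_1,\dots,x_p)$, and the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{theo:diam}}

As $\diam(M)\ge D$, we only need an upper bound. Let $t$ be large, and set
$m=\lceil t^6\rceil$, $\theta=\sqrt{t/2}$ and $j=\lfloor\theta t\rfloor$. Let
$Z$ be the distance between two independent uniform points of $K_m$, before
rescaling.

Let $m/2<a\le m$. With probability $(3a-2)/(3a-1)$, both legs of $G_{a,2}$ are
attached directly to the core. They are then attached at independent uniform
points, and the core is that of $G_{a,1}$ with a stochastically larger total
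length. So $\E_a[Z^j]\le2\E[X_a^j]$. Using \eqref{eq:moment} and
$j\le\sqrt m$, we get:
\[
\E_a[Z^j]\le C\,\frac{g_{3a+1+j}}{g_{3a+1}}\,\E[D^j]
\le C\Big(\frac{3(a-2)}2\Big)^{j/3}\E[D^j].
\]
By Lemma \ref{lem:propag}, we have for all $s>m$:
\[
\E_s[(\sigma_sZ)^j]\le C\,\E[D^j]\le C\,j!\,\theta^{-j}\,\E[\e^{\theta D}].
\]
Markov's inequality and Theorem \ref{theo:D} give, uniformly in $s>m$:
\[
\log\P(\sigma_sZ>t)\le-\theta t+\frac23\theta^3+o(t^{3/2})
=-\frac{\sqrt2}3\,t^{3/2}+o(t^{3/2}).
\]
Assume that $\diam(\ct_s)>t+4$ and $H_m\le1$. Then $K_m$ contains a segment of
length more than $t+2$. So, given $K_m$, we have $\sigma_sZ>t$ with
probability at least $|K_m|^{-2}$. Therefore:
\[
\P(\diam(\ct_s)>t+4)\le\P(H_m>1)+\P(|K_m|>t^6)+t^{12}\,\P(\sigma_sZ>t).
\]
By Proposition \ref{prop:H}, the first two terms are at most
$Ct^6\e^{-ct^2}$. We conclude by letting $s\to\infty$, thanks to Lemma
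\ref{lem:cv}.

\subsection{Proof of Theorem \ref{theo:mass}}

We denote by $\mu_s$ the probability measure of $\ct_s$, and we set
$\Lambda=\log(1/\eps)$. We say that an event holds with high probability if
its probability tends to $1$ when $s\to\infty$ and then $\eps\to0$, the first
limit being a lower limit.

Let $V(r)=\mu_s^{\otimes2}\{(x,y);\,d(x,y)\le r\}$. By Lemma \ref{lem:cv} and
Theorem \ref{theo:D} (ii), we have:
\begin{equation}\label{eq:V}
\limsup_{s\to\infty}\E[V(r)]\le\P(D\le r)\le Cr^3 .
\end{equation}
Let $m=m(\eps)\le\eps^{-4}$ tend to infinity, and set $\rho=m^{-1/3}$. By
Proposition \ref{prop:H} and \eqref{eq:V}, we have with high probability:
\begin{equation}\label{eq:good}
H_m\le\rho\Lambda^2,\qquad|K_m|\le\rho^{-2}\Lambda,\qquad
\sum_i\mu_s(T_i)^2\le V(2\rho\Lambda^2)\le\rho^3\Lambda^7 .
\end{equation}
Moreover $\mu_s(K_m)$ goes to $0$ in probability as $s\to\infty$, since the
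total length of $\ct_s$ goes to infinity. Notice also that an $r$-separated
subset of $K_m$ has at most $1+2|K_m|/r$ points.

\begin{lem}\label{lem:lower}
With high probability, every open ball of radius $\eps/2$ in $\ct_s$ has mass
at least $\eps^3\Lambda^{-24}$.
\end{lem}

\begin{proof}
We take $m=\lceil\eps^{-3}\Lambda^{33}\rceil$, so that
$\rho\sim\eps\Lambda^{-11}$. We condition on $K_m$ and $(T_i)$. We may assume
that $H_m$, $|K_m|$ and $\sum_i\mu_s(T_i)^2$ satisfy the bounds
\eqref{eq:good}, that $\mu_s(K_m)\le1/4$ and, by \eqref{eq:V}, that
$\diam(K_m)\ge\eps$. Call $T_i$ light if $\mu_s(T_i)\le4\rho^3\Lambda^7$. The
light trees carry a mass at least $1/2$.

A ball $B$ of $K_m$ with radius $\eps/8$ has length at least $\eps/8$. By
Lemma \ref{lem:unif}, the mass of the light trees attached to $B$ is a sum of
independent variables bounded by $4\rho^3\Lambda^7$, whose mean is at least
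$\eps\rho^2/(16\Lambda)$. By Chernoff's bound, it is at least
$\eps\rho^2/(32\Lambda)\ge\eps^3\Lambda^{-24}$, except with probability at
most $\exp(-c\Lambda^3)$. The tree $K_m$ is covered by at most $\eps^{-4}$
such balls, so this holds for all of them with high probability. As
$\eps/4+2H_m<\eps/2$, every open ball of $\ct_s$ with radius $\eps/2$ contains
one of these balls and all the trees attached to it.
\end{proof}

\begin{lem}\label{lem:pack}
Let $\eta>0$. With high probability, uniformly in the choice of a
deterministic $\eps'\in[\eps,2\eps]$, we have
$\Delta_{\eps'}(\ct_s)\le\eta$.
\end{lem}

\begin{proof}
We now take $m=\lceil\eps^{-3/2}\rceil$, so that $\rho\sim\eps^{1/2}$. All the
bounds below hold with high probability. Let $T_i^\circ$ be the set of points
of $T_i$ at distance more than $\eps'/2$ from its root. Let $n_i$ be the
largest cardinal of an $\eps'$-separated subset of $T_i^\circ$, and let
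$n=\sum_in_i$. Let $A$ be any $\eps'$-packing of $\ct_s$, and let $A'$ be the
set of its points which lie in no $T_i^\circ$.

Two points in distinct sets $T_i^\circ$ are at distance more than $\eps'$, so
$n\le\#A$. As $\#(A\cap T_i^\circ)\le n_i$, we get:
\begin{equation}\label{eq:A}
\sum_i\big|n_i-\#(A\cap T_i^\circ)\big|\le\#A' .
\end{equation}
The $2\eps$-neighborhood of $K_m$ can be partitioned into at most
$C\eps^{-2}\Lambda$ sets of diameter at most $6\eps$. By \eqref{eq:V}, we have
$V(6\eps)\le\eps^3\Lambda$. By the Cauchy-Schwarz inequality, this
neighborhood has mass at most $C\eps^{1/2}\Lambda$. It contains the disjoint
open balls of radius $\eps/2$ centered at the points of $A'$. Hence Lemma
\ref{lem:lower} gives $\#A'\le C\eps^{-5/2}\Lambda^{25}$. In the same way,
using \eqref{eq:good}, we get:
\[
n_i\le\mu_s(T_i)\,\eps^{-3}\Lambda^{24}\le\eps^{-9/4}\Lambda^{28}.
\]
On the other hand, $\ct_s$ can be partitioned into $\#A$ sets of diameter at
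most $4\eps$, so that $\#A\ge1/V(4\eps)\ge\eps^{-3}/\Lambda$. We deduce that
$\#A'/\#A$ and $\max_in_i/n$ tend to $0$, uniformly in $A$.

By \eqref{eq:A} and since $H_m$ tends to $0$, the uniform probability measure
on $A$ is close for $d_{\rm P}$ to $\sum_i(n_i/n)\delta_{x_i}$, which does not
depend on $A$. Similarly, $\mu_s$ is close to $\sum_i\mu_s(T_i)\delta_{x_i}$.
In both sums, the weights are functions of the rooted trees $(T_i)$, their
maximum tends to $0$ and their sum tends to $1$. By Lemma \ref{lem:unif} and
Chebyshev's inequality, both measures give to a Borel subset $B$ of $K_m$,
chosen as a function of $K_m$, a mass close to $|B|/|K_m|$. Finally, by Lemma
\ref{lem:cv}, we can partition $K_m$ into sets of diameter at most $\eta/2$,
whose number is tight uniformly in $s$ and $m$. So the Prokhorov distance
between the two measures is at most $2\eta/3$ with high probability, and the
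result follows.
\end{proof}

It remains to pass to the limit. By Lemma \ref{lem:cv} and the Skorokhod
representation theorem, we may assume that $\ct_s$ converges to $\cm$ almost
surely. Let $A$ be an $\eps$-packing of $M$. Let $\eps'>\eps$ be smaller than
all the distances between distinct points of $A$. For $s$ large enough,
$\ct_s$ contains an $\eps'$-separated set which approximates $A$ and has the
same cardinal. This set is an $\eps'$-packing, because for $s$ large enough
every $\eps'$-separated subset of $\ct_s$ yields an $\eps$-separated subset of
$M$ with the same cardinal. Therefore:
\[
\Delta_\eps(\cm)\le\liminf_{\eps'\downarrow\eps}\ \liminf_{s\to\infty}\
\Delta_{\eps'}(\ct_s).
\]
The same approximation shows that $\Delta_\eps$ is lower semi-continuous on
each of the Borel subsets of $\K$ where the cardinal of $\eps$-packings is
constant, so that it is measurable. By Fatou's lemma, we get for $\eta>0$:
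\[
\P(\Delta_\eps(\cm)>\eta)\le\sup_{\eps'\in[\eps,2\eps]}\
\limsup_{s\to\infty}\ \P(\Delta_{\eps'}(\ct_s)>\eta).
\]
By Lemma \ref{lem:pack}, the right-hand side goes to $0$ with $\eps$. In
particular, along some deterministic sequence of values of $\eps$, the uniform
measures on $\eps$-packings of $M$ converge almost surely to $\mu$. As
packings depend only on $(M,d)$, this completes the proof of Theorem
\ref{theo:mass}.

\end{document}
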